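\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\PM}{\mathrm{PM}}
\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\supp}{supp}

\title{Negations are powerful even in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that planar perfect matching, the problem behind Valiant's 1980
separation of monotone and general arithmetic circuits, is also hard for
monotone \emph{Boolean} computation.
\begin{enumerate}
\item Deciding whether a subgraph of the $n\times n$ triangular grid has a
perfect matching requires monotone circuits of size $2^{n^{\Omega(1)}}$. This
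solves an open problem of Cavalar, Fabris, Mukhopadhyay, Srinivasan and
Yehudayoff (2025).
\item The same function has monotone formula size $2^{\Theta(n)}$ and monotone
depth $\Theta(n)$. This is a tight planar analogue of the theorem of Raz and
Wigderson (1992).
\item Perfect matching in bipartite planar graphs has monotone circuits of
polynomial size, but maximum matching in such graphs needs exponential size.
A minor-closed class has polynomial-size monotone circuits for perfect matching
exactly when its treewidth is bounded.
\end{enumerate}
Perfect matching has no planarizing gadget, so the usual way of transferring a
lower bound to the plane is unavailable. We show that a partial gadget without
four-cycles can nevertheless be drawn in the plane, and we give a lifting
argument that works for such a gadget.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background and results}

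For a graph $G$, the monotone function $\PM_G:\{0,1\}^{E(G)}\to\{0,1\}$ accepts
the sets of edges that contain a perfect matching of $G$. Its arithmetic
counterpart is $P_G=\sum_M\prod_{f\in M}x_f$, where $M$ ranges over the perfect
matchings. All gates in this paper have fan-in two.

\paragraph{Separation for circuits.}
When $G$ is planar, $P_G$ is a Pfaffian~\cite{Kas67}, so both $P_G$ and $\PM_G$
have small circuits of low depth. Valiant~\cite{Val80} showed that $P_G$ needs
exponentially large monotone arithmetic circuits when $G$ is a triangular grid.
A bound of this type need not carry over to the Boolean function. For instance,
the spanning tree polynomial is hard for monotone circuits~\cite{JS82}, while
connectivity is easy for them.

Monotone Boolean lower bounds for matching have been proved for dense graphs.
For $G=K_{n,n}$, Razborov~\cite{Raz85} obtained the bound $n^{\Omega(\log n)}$,
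and Cavalar, G\"o\"os, Riazanov, Sofronova and Sokolov~\cite{CGRSS25} obtained
the first exponential bound. Cavalar, Fabris, Mukhopadhyay, Srinivasan and
Yehudayoff~\cite[Section~1.3]{CFMSY25} asked whether the problem remains hard
on planar graphs. We know of no earlier superpolynomial circuit lower bound in
that case. Our first result is an exponential one.

Let $T_n$ be the graph on $[n]^2$ in which $(i,j)$ is joined to $(i+1,j)$,
$(i,j+1)$ and $(i+1,j+1)$.

\begin{theorem}\label{thm:circuits}
There is a constant $\varepsilon>0$ such that the following hold for all large
even $n$.
\begin{enumerate}
\item $\PM_{T_n}$ has uniform Boolean circuits of polynomial size and depth
$O(\log^2n)$.
\item Every monotone circuit for $\PM_{T_n}$ has size at least
$2^{n^{\varepsilon}}$.
\end{enumerate}
\end{theorem}

\paragraph{Separation for formulas.}
Raz and Wigderson~\cite{RW92} proved that perfect matching on $N$ vertices has
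monotone depth $\Theta(N)$. On planar graphs, recursion over separators gives
depth $O(\sqrt N)$. We show that this recursion is optimal.

\begin{theorem}\label{thm:formulas}
For even $n$, the function $\PM_{T_n}$ has monotone formula size
$2^{\Theta(n)}$ and monotone depth $\Theta(n)$.
\end{theorem}

As observed in~\cite{HY21,CFMSY25}, reading $+$ as $\vee$ and $\times$ as
$\wedge$ turns a monotone arithmetic circuit for any power of $P_G$ into a
monotone Boolean circuit for $\PM_G$. This gives the following.

\begin{corollary}\label{cor:powers}
For even $n$, the polynomial $P_{T_n}$ has arithmetic circuits of polynomial
size, but each of its positive powers requires monotone arithmetic circuits of
size $2^{n^{\Omega(1)}}$ and monotone arithmetic formulas of size
$2^{\Omega(n)}$.
\end{corollary}

A separation for all powers of a polynomial first appeared in~\cite{CFMSY25},
and was made explicit and exponential in~\cite{CFMSY26}. Both works use
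polynomials built for the purpose. Corollary~\ref{cor:powers} shows that the
classical example already has this property.

\paragraph{Where hardness begins.}
The diagonals of $T_n$ are essential: by the first item below, the problem is
easy on the square grid. That item is a monotone implementation of a known
algorithm~\cite{Thu90,MN95}. The second item shows that it does not extend from
perfect matchings to maximum matchings.

\begin{theorem}\label{thm:bipartite}
The following hold for all large $N$.
\begin{enumerate}
\item For every bipartite planar graph $G$ on $N$ vertices, $\PM_G$ has a
monotone circuit of size $N^{O(1)}$ and depth $O(\log^2N)$.
\item There are a bipartite planar graph on $N$ vertices, of maximum degree
three, and a number $t$, such that deciding whether a subgraph has a matching
with $t$ edges requires monotone circuits of size $2^{N^{\Omega(1)}}$ and
monotone formulas of size $2^{\Omega(\sqrt N)}$.
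\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:minors}
Let $\mathcal C$ be a minor-closed class of graphs. The functions $\PM_G$ with
$G\in\mathcal C$ have monotone circuits of polynomial size if and only if
$\mathcal C$ has bounded treewidth.
\end{corollary}

\subsection{Challenges and proof ideas}

We use the language of the Karchmer--Wigderson game~\cite{KW90}. Alice has a
perfect matching, Bob has a subgraph with no perfect matching, and they look
for an edge that Alice has and Bob lacks.

\paragraph{Two obstacles.}
First, no gadget removes crossings while preserving perfect
matchings~\cite{GKMST16}. Second, planar duality helps monotone circuits. If a
planar flow problem with fixed demands is infeasible, then a single negative
cycle in the dual graph proves this, and a monotone circuit can search for the
cycle. We avoid the second obstacle by using many terminals that absorb any
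even amount of flow. These terminals account for all the non-bipartite edges in
our main construction, and they allow Bob's cut to consist of many dual cycles.

\paragraph{Drawing a gadget in the plane.}
We route $k+1$ pigeons to $k$ holes across a board of squares, in the spirit of
the lower bounds for the mutilated chessboard~\cite{DR01}. The flow near each
side $e$ of a square is hidden as $g(x_e,y_e)$, where Alice knows $x_e$ and Bob
knows $y_e$. The side has one door for each possible value of $y_e$. Alice
prepares a flow for every door, and Bob's cut passes through the door that he
selects.

The curves that serve different doors must cross, and at a crossing Alice has
to satisfy two of them with one number. We resolve this by taking $g$ to be a
\emph{partial} function whose domain, as a bipartite graph, has no four-cycle.
For any two doors, at most one symbol of Alice then needs both curves, and we
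tune the crossing to that symbol in advance. The crossing behaves correctly
only on the domain of $g$, so there is no conflict with~\cite{GKMST16}.

\paragraph{Formula lower bounds.}
A formula partitions the input pairs into rectangles, each of which names a
pigeon with no hole. We construct a signed measure that is exponentially small
on each such rectangle and has total mass $1/(k+1)$. It combines the idea of
hiding a planted solution by symmetry~\cite{RW92,GP18} with a spectral estimate
of the kind used in the pattern matrix method~\cite{She11}. A gadget of
constant size suffices, which is why the bound is tight.

\paragraph{Circuit lower bounds.}
Garg, G\"o\"os, Kamath and Sokolov~\cite{GGKS20} lift resolution lower bounds to
monotone circuits by discarding a few rows and columns at each gate. We follow
this plan. Their theorem is for the index gadget, however, and does not apply
to ours. We instead decompose rectangles by restoring density for the two
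players in turn. Such decompositions originate in~\cite{GLMWZ16,KMR17,GPW20},
and density was used with general low-discrepancy gadgets in~\cite{CFKMP21}.
Our version confines all errors to a few rows and columns. Together with the
signed measure it gives a compression lemma: for a suitable $L$, a rectangle
that can be cut into $2L$ pieces, each naming a pigeon, can be cut into $L$
such pieces once the errors are discarded.

\subsection{Open problems}

\paragraph{The exponent.}
Theorem~\ref{thm:circuits} is far from the upper bound $2^{O(n)}$. Our proof
gives $\varepsilon=1/1000$, and we have not optimized it. The loss comes from
the polynomial size of the gadget in Section~\ref{sec:circuits}. Is the
monotone circuit size of $\PM_{T_n}$ equal to $2^{\Theta(n)}$?

\paragraph{Other models.}
Does planar perfect matching require large monotone span programs? Our results
also leave open the problem of proving lower bounds for all monotone multiples
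of a polynomial~\cite{HY21}.

\paragraph{Organization of the paper.}
Section~\ref{sec:upper} gives the upper bounds, and Section~\ref{sec:graphs}
builds the hard graphs. Sections~\ref{sec:formulas} and~\ref{sec:circuits}
prove the lower bounds for formulas and for circuits.

\section{Upper bounds}\label{sec:upper}

\subsection{Circuits with negations}

A planar graph $G$ on $N$ vertices has an orientation for which the Pfaffian of
the symbolic skew-symmetric adjacency matrix is $\pm P_G$~\cite{Kas67}. The
Pfaffian has algebraic branching programs of polynomial size~\cite{MSV04}.
Moreover, $\PM_G(x)=1$ if and only if the determinant of this matrix is nonzero
at $x$, which can be tested in polynomial size and depth
$O(\log^2N)$~\cite{Ber84}. This proves the upper bounds in
Theorem~\ref{thm:circuits} and Corollary~\ref{cor:powers}.

\subsection{Monotone circuits}

\begin{lemma}\label{lem:separator}
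Let $G$ have $N$ vertices. The monotone depth of $\PM_G$ is $O(\sqrt N)$ if $G$
is planar, and $O(\log N)$ if $G$ has bounded treewidth.
\end{lemma}
\begin{proof}
Partition the vertices into $V_1,S,V_2$, with $|V_1|,|V_2|\le2N/3$ and no edge
between $V_1$ and $V_2$. We can take $|S|=O(\sqrt N)$ in the first
case~\cite{LT79} and $|S|=O(1)$ in the second. A subgraph has a perfect matching
if and only if, for some $S_1\subseteq S$, its restrictions to $V_1\cup S_1$
and to $V_2\cup(S\setminus S_1)$ both have one. This step costs depth $|S|+1$,
and we recurse.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bipartite}, item 1]
We may assume that $G$ is connected and has a perfect matching $M$. Fix a plane
drawing and direct all edges from the first colour class to the second. Let
$l(f)$ and $r(f)$ be the faces to the left and right of an edge $f$. The
integer circulations are exactly the maps $f\mapsto h(l(f))-h(r(f))$, where $h$
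is an integer function on the faces. Hence $\PM_G(x)=1$ if and only if some
such $h$ satisfies
\[0\le 1_M(f)+h(l(f))-h(r(f))\le x_f\qquad\text{for all }f.\]
Form a digraph on the faces with an arc $r(f)\to l(f)$ of length $x_f-1_M(f)$
and an arc $l(f)\to r(f)$ of length $1_M(f)$. The system is feasible if and
only if this digraph has no negative cycle.

Let $D_j(u,v,t)$ state that every walk from $u$ to $v$ with at most $2^j$ arcs
has length at least $t$. Each $D_0(u,v,t)$ is a constant or a conjunction of
variables, and
\[D_{j+1}(u,v,t)=\bigwedge_w\ \bigwedge_{t_1+t_2=t+1}
  \bigl(D_j(u,w,t_1)\vee D_j(w,v,t_2)\bigr).\]
We output $\bigwedge_uD_j(u,u,0)$ once $2^j$ exceeds the number of faces. The
walks have length $O(N)$ in absolute value, so only $O(N)$ thresholds matter.
Each of the $O(\log N)$ steps therefore has polynomial size and depth
$O(\log N)$.
\end{proof}

\section{Planar graphs from the pigeonhole principle}\label{sec:graphs}

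\subsection{Placements and their encodings}

Consider a board of unit squares with $k+1$ rows, called \emph{pigeons}, and
$k$ columns, called \emph{holes}. The squares have $\ell=2k^2+4k+1$
\emph{sides} in total, where a shared side is counted once. A side
\emph{touches} the rows and columns of the squares adjacent to it. These are at
most three lines, of which at most two are rows.

A \emph{placement} is a partial injection $\pi$ from pigeons to holes. If
$\pi(i)=j$, we send one unit of flow from the left end of row $i$ to the square
$(i,j)$, and from there out through the top of column $j$. Every side carries
flow $0$ or $1$. The flows through the west, south, east and north sides of a
square satisfy $f_W+f_S=f_E+f_N$.

The \emph{pattern} at a side $e$ lists the flows through all sides of the
squares adjacent to $e$. Given the flow through $e$, the conservation law has
three solutions in each adjacent square, so there are at most $2\cdot3\cdot3=18$
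patterns. Number them, and let $z_e(\pi)\in[18]$ be the number of the pattern
produced by $\pi$. Any spare numbers stand for the zero pattern.

\paragraph{The gadget.}
Let $q$ be a power of $19$, and put
\[\Sigma=\F_q^2,\qquad m=|\Sigma|=q^2,\qquad \rho=m^{-1/5}.\]
Let $C_1,\dots,C_{18}$ be the cosets of the subgroup of $18$th powers in
$\F_q^*$, and let $\Gamma_z=\{(t,t^2):t\in C_z\}$. For $a,b\in\Sigma$, set
$g(a,b)=z$ if $b-a\in\Gamma_z$. If there is no such $z$, then $g(a,b)$ is
undefined. We always take $q$ large enough for the next lemma.

\begin{lemma}\label{lem:gadget}
For large $q$, the following hold.
\begin{enumerate}
\item If $b\ne b'$, there is at most one $a$ for which $g(a,b)$ and $g(a,b')$
are both defined.
\item For every $z$ and every nontrivial character $\xi$ of $\Sigma$, the
average $\lambda_z(\xi)=\E_{\gamma\in\Gamma_z}\xi(\gamma)$ has absolute value
at most $\rho$.
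\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that $b-a=(t,t^2)$ and $b'-a=(t',t'^2)$. Then $b-b'$ determines
$t-t'\ne0$ and $t+t'$. As $q$ is odd, it determines $t$, and hence $a$.

For the second item, fix $c\in C_z$ and a nontrivial additive character $\psi$
of $\F_q$. For some $(\alpha_1,\alpha_2)\ne(0,0)$,
\[\lambda_z(\xi)=\frac1{q-1}\sum_{r\ne0}
  \psi(\alpha_1cr^{18}+\alpha_2c^2r^{36}).\]
Weil's bound~\cite[Theorem~5.38]{LN97} states that
$|\sum_{r\in\F_q}\psi(p(r))|\le(\deg p-1)\sqrt q$ for every nonconstant
polynomial $p$ whose degree is coprime to $q$. Thus
$|\lambda_z(\xi)|\le(35\sqrt q+1)/(q-1)\le q^{-2/5}$.
\end{proof}

\begin{definition}
A pair $(x,y)\in\Sigma^\ell\times\Sigma^\ell$ \emph{encodes} a placement $\pi$
if $g(x_e,y_e)=z_e(\pi)$ for every side $e$. A rectangle
$X\times Y\subseteq\Sigma^\ell\times\Sigma^\ell$ is \emph{labelled} if some
pigeon $i$, its label, is unplaced in every placement encoded by a pair in
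$X\times Y$.
\end{definition}

The rest of this section proves the following lemma and then transfers it to
$T_n$.

\begin{lemma}[Planar reduction]\label{lem:reduction}
There is a planar graph $G=G_{k,q}$ of maximum degree three with $O(k^2m^8)$
vertices, coloured black and white so that no two black vertices are adjacent,
and there are edge sets $M_x,G_y\subseteq E(G)$ for $x,y\in\Sigma^\ell$, such
that the following hold.
\begin{enumerate}
\item Every $M_x$ is a perfect matching of $G$.
\item No $G_y$ contains a matching that covers all black vertices.
\item For every edge $f$, the rectangle
$\{x:f\in M_x\}\times\{y:f\notin G_y\}$ is labelled.
\item Some subdivision of $G$ is a subgraph of the square grid of side
$O(k^2m^8)$. If $q$ is a constant, side $O(k)$ suffices.
\end{enumerate}
\end{lemma}

\subsection{Doors, wires and heights}

We first draw an auxiliary plane graph $D$, in the same way in every square.

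On each side place $m$ disjoint segments, away from the corners. These are the
\emph{doors} of the side, and they are indexed by $\Sigma$. The diagonals of a
square cut it into four triangles, one for each side. Let $\kappa$ be a corner
of the square, between the sides $e$ and $e'$. On the open half-diagonal ending
at $\kappa$, place $m^2$ \emph{meeting points}, indexed by $\Sigma^2$. From the
meeting point $(b,b')$ draw two straight \emph{wires}. One goes to door $b$ of
$e$ and the other to door $b'$ of $e'$, in both cases to the endpoint nearer to
$\kappa$. We say that these wires \emph{belong to} $\kappa$.

Each wire is a chord of one triangle. Two wires of the same door do not cross:
inside a triangle they either share an endpoint or run towards opposite
half-diagonals. So every crossing involves \emph{two different doors of the
same side}. Choose the meeting points in general position, so that exactly two
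wires pass through each crossing.

The vertices of $D$ are the door endpoints, the meeting points and the
crossings. Its edges are the doors and the pieces of wires. The sides and
diagonals of the squares are not otherwise part of $D$. A face of $D$ is
\emph{closed} if it lies in the interior of a single square, and \emph{free}
otherwise. A \emph{dart} is an edge with a direction, and $\bar d$ is the
reverse of the dart $d$. For a face $\varphi$, let $\partial\varphi$ be the set
of darts that have $\varphi$ on their left.

\paragraph{Heights and offsets.}
A pattern assigns heights in $\{-1,0,1\}$ to the corners of each of its
squares:
\[h(SW)=0,\qquad h(SE)=-f_S,\qquad h(NE)=f_E-f_S=f_W-f_N,\qquad h(NW)=f_W.\]
When a side is traversed counterclockwise, the height changes by the net flow
out of the square through that side.

Let $\tau$ be a wire of door $b$ of side $e$, belonging to the corner $\kappa$.
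For $a\in\Sigma$, let $h_a(\tau)$ be the height of $\kappa$, in the square
containing $\tau$, under pattern number $g(a,b)$ at $e$. If $g(a,b)$ is
undefined, use the zero pattern.

Let $c$ be a crossing of wires $\tau,\tau'$ of doors $b\ne b'$. If some $a$ has
both $g(a,b)$ and $g(a,b')$ defined, then this $a$ is unique by
Lemma~\ref{lem:gadget}, and we define the \emph{offsets}
\[o(c,\tau)=-h_a(\tau),\qquad o(c,\tau')=-h_a(\tau').\]
Otherwise both offsets are $0$. We also put $o(c,\tau)=0$ when $c$ is an end of
$\tau$. The offsets do not depend on the inputs of the players.

\paragraph{Alice's flow.}
Given $x$, we assign heights to the vertices of $D$, separately in each square.
For a wire $\tau$ of side $e$, write $h_x(\tau)=h_{x_e}(\tau)$.
\begin{itemize}
\item A door endpoint gets the common value $h_x(\tau)$ of its wires in the
square.
\item A meeting point gets $h_x(\tau)$ for a fixed one of its two wires.
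\item A crossing $c$ of wires $\tau,\tau'$ of doors $b,b'$ of $e$, listed in a
fixed order, gets $h_x(\tau)+o(c,\tau)$ if $g(x_e,b)$ is defined, and
$h_x(\tau')+o(c,\tau')$ otherwise.
\end{itemize}
If $g(x_e,b)$ and $g(x_e,b')$ are both defined, then both expressions in the
last rule equal $0$. Consequently, for every wire $\tau$ of a door $b$ of $e$,
\begin{equation}\label{eq:crossing}
\text{if $g(x_e,b)$ is defined, every crossing $c$ on $\tau$ has height }
h_x(\tau)+o(c,\tau).
\end{equation}

Let $\omega_x(d)$ be the height of the head of the dart $d$ minus the height of
its tail. For a door shared by two squares, both squares give the same value,
namely the signed flow through that side in the pattern of the door. Heights
lie in $[-2,2]$. The boundary of a closed face is a union of closed walks in
one square. Therefore
\begin{equation}\label{eq:flow}
\omega_x(\bar d)=-\omega_x(d),\qquad|\omega_x(d)|\le4,\qquad
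\sum_{d\in\partial\varphi}\omega_x(d)=0\quad\text{for closed }\varphi.
\end{equation}

\paragraph{Bob's cut.}
Given $y$, select door $y_e$ on every side $e$. At each corner of a square $v$,
select the two wires that join the selected doors through a meeting point. The
four doors and eight wires form a simple closed curve $\gamma_v$, which we
orient counterclockwise. Every face inside $\gamma_v$ is closed.

Let $B_y$ consist of the darts of all the curves $\gamma_v$, except for doors
shared by two squares. Give each $d\in B_y$ a \emph{capacity} $u_y(d)$. A dart
from $c$ to $c'$ along a wire $\tau$ has capacity $o(c',\tau)-o(c,\tau)$. A
door has capacity $-1$ on the left boundary of the board, $1$ on the top
boundary, and $0$ on the other two boundaries. The capacities along a wire sum
to zero, so
\begin{equation}\label{eq:cut}
\sum_{d\in B_y}u_y(d)=k-(k+1)=-1.
\end{equation}

\begin{claim}\label{clm:violation}
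Suppose that $(x,y)$ encodes $\pi$, and that $d\in B_y$ satisfies
$\omega_x(d)>u_y(d)$. Then $d$ is a door at the left end of a row that $\pi$
leaves unplaced.
\end{claim}
\begin{proof}
The two selected wires at a corner have the same value of $h_x$, namely the
height of that corner under $\pi$. Together with~\eqref{eq:crossing}, this shows
that every vertex $c$ of a selected wire $\tau$, including its ends, has height
$h_x(\tau)+o(c,\tau)$. Thus $\omega_x=u_y$ along the selected wires.

On a selected boundary door, $\omega_x$ is the net flow of $\pi$ out of the
board. This is $0$ at the bottom and on the right, and at most $1$ at the top.
At the left end of row $i$ it is $-1$ unless $i$ is unplaced.
\end{proof}

\subsection{From flows to matchings}

We enforce the conservation law in~\eqref{eq:flow} by a piece of the hexagonal
lattice.

\begin{claim}\label{clm:half}
Given $2r$ white vertices on a circle, called ports, one can add $O(r^2)$
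vertices inside the circle to form a plane bipartite graph with the following
properties. Ports have degree at most two, and new vertices have degree at most
three. For any $r$ ports, some matching covers exactly these ports and the new
vertices. Every matching that covers the black vertices covers at least $r$
ports.
\end{claim}
\begin{proof}
Call the ports $w_{0,1},\dots,w_{0,2r}$, in order. For $j\in[r]$ and
$i\in[2r-j]$, add a black vertex $b_{j,i}$ adjacent to $w_{j-1,i}$ and
$w_{j-1,i+1}$. If $j<r$, also add a white vertex $w_{j,i}$ adjacent to
$b_{j,i}$. The black vertices outnumber the new white vertices by $r$, which
gives the last property.

We build the required matching layer by layer. Suppose that $r$ white vertices
of layer $j-1$ are waiting to be covered, and choose a position $i_0$ in that
layer that is not waiting. Match a waiting $w_{j-1,i}$ to $b_{j,i}$ if $i<i_0$,
and to $b_{j,i-1}$ if $i>i_0$. If $j=r$, we are done. Otherwise match each
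remaining $b_{j,i}$ to $w_{j,i}$, which leaves $r$ vertices of layer $j$
waiting.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:reduction}]
Across each edge of $D$ draw $16$ disjoint \emph{tokens}. A token is a path
with a black middle vertex on the edge and a white \emph{port} on each side.
Every dart numbers the tokens of its edge $1,\dots,16$ from tail to head.

In a closed face, bring the ports along disjoint arcs to a small circle, as in
the construction of the dual graph, and insert the graph of
Claim~\ref{clm:half}. In a free face $\varphi$, for each $d\in\partial\varphi$
and $i\in[8]$, join the ports of tokens $2i-1$ and $2i$ on the left of $d$.
This defines $G$. It is planar, it has maximum degree three, and no two black
vertices are adjacent. Each square contains $O(m^4)$ edges of $D$, so $G$ has
$O(k^2m^8)$ vertices.

A matching \emph{gives} a token to the left of a dart if it matches the middle
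vertex to the port on the right. The left port is then available to the face
in which it lies.

\emph{Item 1.} Let $M_x$ give the first $2\omega_x(d)+8$ tokens of every dart
$d$ to its left, and the other tokens to its right. By~\eqref{eq:flow}, the
rules for $d$ and $\bar d$ agree, and every closed face is given exactly half
of its tokens. Claim~\ref{clm:half} completes the matching in the closed faces.
A free face is given an initial segment of even length along each dart, and
these ports are matched in pairs.

\emph{Item 2.} Obtain $G_y$ from $E(G)$ as follows. For each $d\in B_y$ and
each token of $d$ with number greater than $2u_y(d)+8$, delete the edge between
its middle vertex and its right port. Suppose that a matching in $G_y$ covers
all black vertices. Define $\omega(d)$ so that $2\omega(d)+8$ tokens are given
to the left of $d$. Then $\omega(\bar d)=-\omega(d)$, and $\omega\le u_y$ on
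$B_y$. Claim~\ref{clm:half} gives $\sum_{d\in\partial\varphi}\omega(d)\ge0$ for
every closed face $\varphi$.

Add these inequalities over all faces inside the curves $\gamma_v$. The edges
strictly inside a curve cancel, and so do the selected doors shared by two
squares. What remains is $\sum_{d\in B_y}\omega(d)\ge0$, which
contradicts~\eqref{eq:cut}.

\emph{Item 3.} If $f$ is not part of a token, its rectangle is empty. Otherwise
$f$ lies on the right of a unique dart $d$. If $f\in M_x\setminus G_y$, then
$d\in B_y$ and $\omega_x(d)>u_y(d)$. When $(x,y)$ encodes $\pi$,
Claim~\ref{clm:violation} says that $d$ is at the left end of a row unplaced by
$\pi$. This row depends only on $f$, so it is a label. If the rectangle
contains no encoding pair, any pigeon is a label.

\emph{Item 4.} Every planar graph with $N$ vertices and maximum degree at most
four has a subdivision in the square grid of side $O(N)$~\cite{Val81}. This
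gives the first bound. If $q$ is constant, we draw $G$ using the same
constant-size polygonal picture in every square, plus the ports and pairing
edges just outside the boundary doors. Since the degrees are at most three,
this periodic drawing can be traced on a grid with a constant number of points
per square.
\end{proof}

\subsection{Embedding in the triangular grid}

\begin{lemma}\label{lem:embed}
Let $G$ have maximum degree at most three and a perfect matching $M$. Suppose
that a subdivision of $G$ is a subgraph of the $r\times r$ square grid. Then,
for every even $n\ge6r$, the function $\PM_G$ is obtained from $\PM_{T_n}$ by
fixing variables.
\end{lemma}
\begin{proof}
We find in $T_n$ a subdivision of $G$ that adds an even number of vertices to
each edge, together with a perfect matching of the remaining vertices. This
suffices. Keep the first edge of each subdivided path as a variable, set all
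other edges of the subdivision and of the extra matching to $1$, and set
everything else to $0$.

Stretch the given drawing by a factor of three, and replace each grid point by
a $2\times2$ block of $T_n$. Each original point of the drawing becomes a
\emph{hub} block. Each original grid edge of the drawing becomes a $2\times4$
\emph{ladder} between two hubs. All other blocks are matched internally.

In a hub we use only the edges of its four-cycle. If the drawing leaves the hub
in at most two directions, we route it through two adjacent vertices and match
the other two. If such a hub represents a vertex of $G$, we choose as the
branch vertex the one farther from the exit of its $M$-edge. Now suppose that
the drawing leaves in three directions, say north, west and south. Up to
reflection, the $M$-edge leaves north or west. Take the south-west corner as
the branch vertex, and leave south directly.
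\begin{itemize}
\item If the $M$-edge leaves north, leave west directly and leave north through
the north-west corner. Match the two eastern corners.
\item If it leaves west, leave west through the north-west corner, and leave
north through the two eastern corners.
\end{itemize}
So the hub of a vertex adds one subdivision vertex to its $M$-edge and an even
number to its other edges. Each $M$-edge receives one such vertex at both ends.

It remains to cross each ladder between prescribed rows, by a path with an even
number of vertices whose complement in the ladder has a perfect matching.
Consider a horizontal ladder with top row $t_1,\dots,t_4$ and bottom row
$b_1,\dots,b_4$, so that the diagonals are $b_it_{i+1}$. To stay in one row,
use that row. To change rows, use $b_1b_2t_3t_4$ or $t_1b_1t_2b_2b_3b_4$.
Vertical ladders are symmetric.
\end{proof}

We say that a monotone circuit on the edges of $G_{k,q}$ is a
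\emph{$(k,q)$-distinguisher} if it accepts every $M_x$ and rejects every $G_y$.
The two lemmas give two sources of distinguishers.
\begin{enumerate}
\item[(a)] A monotone circuit for $\PM_{T_n}$ restricts to a distinguisher
whenever $n$ is even and exceeds a bound of order $k^2m^8$. For constant $q$,
a bound of order $k$ suffices.
\item[(b)] Delete from $G_{k,q}$ the edges between white vertices, and let $t$
be the number of black vertices. The remaining graph is bipartite. A monotone
circuit that tests its subgraphs for a matching with $t$ edges is a
distinguisher.
\end{enumerate}

\section{Formula separation}\label{sec:formulas}

\subsection{Partitions into labelled rectangles}

Let $\chi(R)$ be the least number of labelled rectangles that partition the
rectangle $R$. A subrectangle of a labelled rectangle is labelled, so $\chi$ is
monotone under inclusion. To a gate $v$ of a distinguisher we attach the
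rectangle
\[R_v=\{x:v(M_x)=1\}\times\{y:v(G_y)=0\}.\]
For the output gate this is $\Sigma^\ell\times\Sigma^\ell$. For a variable it
is labelled, by Lemma~\ref{lem:reduction}, and for a constant it is empty.

If $v$ has children $v_1,v_2$, then $R_v$ is the disjoint union of a
subrectangle of $R_{v_1}$ and a subrectangle of $R_{v_2}$. Indeed, at an $\vee$
gate we split the rows according to $v_1(M_x)$, and at an $\wedge$ gate we
split the columns according to $v_1(G_y)$. Thus, for every rectangle $R$,
\begin{equation}\label{eq:subadd}
\chi(R_v\cap R)\le\chi(R_{v_1}\cap R)+\chi(R_{v_2}\cap R).
\end{equation}
In particular, a distinguisher that is a formula has at least
$\chi(\Sigma^\ell\times\Sigma^\ell)$ leaves.

\subsection{A signed measure}

Write $\Pr_\pi$ and $\E_\pi$ for the uniform distribution on the pairs that
encode $\pi$. Under it, $x$ is uniform, and the differences $y_e-x_e$ are
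uniform in $\Gamma_{z_e(\pi)}$, independently of each other and of $x$. So for
real functions $p,p'$ on $\Sigma^\ell$,
\begin{equation}\label{eq:fourier}
\E\nolimits_\pi[p(x)p'(y)]=\sum_\xi\overline{\widehat p(\xi)}\,
\widehat{p'}(\xi)\prod_{e\in\supp\xi}\lambda_{z_e(\pi)}(\xi_e).
\end{equation}
Here $\xi$ ranges over the characters of $\Sigma^\ell$, and $\supp\xi$ is the
set of sides at which $\xi_e$ is nontrivial.

Fix a placement $\pi_0$ and a set $H$ of $h$ holes that $\pi_0$ does not use.
Write the number of pigeons unplaced by $\pi_0$ as $h+\Delta$. Then
$\Delta\ge1$ and $h+\Delta\le k+1$. Let $\sigma$ be a uniformly random injection
from $H\cup\{0\}$ to these pigeons. For $U\subseteq H$, let $\pi(\sigma,U)$
extend $\pi_0$ by sending $\sigma(j)$ to $j$ for every $j\in H\setminus U$. The
pigeon $\sigma(0)$ is never placed.

Once $\sigma$ is fixed, the flow along a given row or column depends on the
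membership in $U$ of at most one hole. Hence
\begin{equation}\label{eq:local}
z_e(\pi(\sigma,U))\text{ depends on the membership in $U$ of at most three
holes.}
\end{equation}
Define a signed measure on pairs by
\[W(R)=\sum_{U\subseteq H}\frac{(-1)^{|U|}}{\Delta+|U|}\,
  \E_\sigma\Pr\nolimits_{\pi(\sigma,U)}[R].\]

\begin{lemma}\label{lem:small}
Every labelled rectangle $R$ satisfies $|W(R)|\le2^h\rho^{h/3}$.
\end{lemma}
\begin{proof}
Let $R=X\times Y$ have label $i$. Fix $U$ and condition on the placement
$\pi=\pi(\sigma,U)$. Then $\sigma(0)$ is uniform among the $\Delta+|U|$ pigeons
unplaced by $\pi$. If $\Pr_\pi[R]>0$, then $i$ is one of them. It follows that
\[W(R)=\E_\sigma\Bigl[1_{\sigma(0)=i}\sum_{U\subseteq H}(-1)^{|U|}
  \Pr\nolimits_{\pi(\sigma,U)}[R]\Bigr].\]
Fix $\sigma$ and expand the probability by~\eqref{eq:fourier}. If
$|\supp\xi|<h/3$, then by~\eqref{eq:local} some hole of $H$ has no effect on
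the term of $\xi$, and this term cancels in the sum over $U$. For every other
$\xi$, the product in~\eqref{eq:fourier} has absolute value at most
$\rho^{h/3}$. Finally,
$\sum_\xi|\widehat{1_X}(\xi)||\widehat{1_Y}(\xi)|\le1$ by Cauchy--Schwarz and
Parseval.
\end{proof}

The next lemma computes the total mass of $W$. Its second part is used in
Section~\ref{sec:circuits}. Put
\[\beta_j=\int_0^1\theta^{\Delta-1}(1-\theta)^j\,d\theta
 =\frac{(\Delta-1)!\,j!}{(\Delta+j)!}.\]

\begin{lemma}\label{lem:beta}
For a function $\phi$ on the subsets of $H$, let
$\Lambda(\phi)=\sum_U(-1)^{|U|}\phi(U)/(\Delta+|U|)$. Then
$\Lambda(1)=\beta_h$. If $|\phi|\le1$ and $\phi$ depends on the membership of
at most $r$ holes, then $|\Lambda(\phi)|\le\ell^r\beta_h$.
\end{lemma}
\begin{proof}
Substitute $1/(\Delta+|U|)=\int_0^1\theta^{\Delta+|U|-1}d\theta$. Summing over a
hole on which $\phi$ does not depend contributes a factor $1-\theta$. This gives
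$\Lambda(1)=\beta_h$. In the second part we may assume that $r\le h$, and the
same computation gives $|\Lambda(\phi)|\le2^r\beta_{h-r}$. Now use
$\beta_{j-1}/\beta_j=(\Delta+j)/j\le k+2$ and $2(k+2)\le\ell$.
\end{proof}

\paragraph{Wrapping up.}
\begin{proof}[Proof of Theorem~\ref{thm:formulas}]
Fix a constant $q$ with $\rho\le1/64$. Let $\pi_0$ be empty and let $H$ contain
all holes, so that $h=k$ and $\Delta=1$. The total mass of $W$ is
$\beta_k=1/(k+1)$, while Lemma~\ref{lem:small} bounds the mass of a labelled
rectangle by $2^{-k}$. So every formula that is a $(k,q)$-distinguisher has at
least $2^k/(k+1)$ leaves.

By (a), with $k=\Omega(n)$, every monotone formula for $\PM_{T_n}$ has size
$2^{\Omega(n)}$. Hence the monotone depth is $\Omega(n)$. The matching upper
bounds follow from Lemma~\ref{lem:separator}.
\end{proof}

\section{Circuit separation}\label{sec:circuits}

Throughout this section $k$ is large, $q$ is the least power of $19$ with
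$q\ge\ell^{30}$, and
\[K=\ell^7,\qquad s=\lfloor k/500\rfloor,\qquad L=m^{19s}.\]
Thus $m=\Theta(\ell^{60})$ and $\rho\le\ell^{-12}$. Let $\mu$ be the uniform
probability measure on $\Sigma^\ell$.

\subsection{A compression lemma}

\begin{definition}
Let $I$ be a set of sides. A nonempty set $X\subseteq\Sigma^\ell$ is
\emph{$I$-dense} if all its elements agree on $I$, and
\[\Pr_{x\in X}[x_S=\alpha]\le(K/m)^{|S|}\]
for every set $S$ of sides disjoint from $I$ and every $\alpha\in\Sigma^S$. A
rectangle $X\times Y$ is $I$-dense if $X$ and $Y$ are. Such a rectangle is
\emph{safe} if some placement $\pi$ places all rows touched by $I$ and
satisfies $g(x_e,y_e)=z_e(\pi)$ for all $e\in I$, where $x_e,y_e$ are the
fixed values.
\end{definition}

We need two lemmas, which are proved in the next two subsections.

\begin{lemma}[Safe rectangles are hard]\label{lem:safe}
If $X\times Y$ is $I$-dense and safe, $|I|\le3s$, and
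$\mu(X)\mu(Y)\ge m^{-7s}$, then $\chi(X\times Y)>2L$.
\end{lemma}

\begin{lemma}[Two-sided partition]\label{lem:partition}
For every rectangle $A\times B$ there are sets $A_0,B_0$ with
$\mu(A_0),\mu(B_0)\le\ell^{-s}$, and disjoint subrectangles of $A\times B$ that
cover $(A\setminus A_0)\times(B\setminus B_0)$, with the following property.
Each of these subrectangles $X\times Y$ is $I$-dense for some $I$ with
$|I|\le3s$, and has $\mu(X)\mu(Y)\ge m^{-7s}$.
\end{lemma}

Together they allow us to undo the doubling in~\eqref{eq:subadd}.

\begin{lemma}[Compression]\label{lem:compress}
If $\chi(A\times B)\le2L$, then there are sets $A_0,B_0$ of measure at most
$\ell^{-s}$ each such that $\chi((A\setminus A_0)\times(B\setminus B_0))\le L$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:partition}. Its subrectangles are disjoint and have measure
at least $m^{-7s}$, so there are at most $m^{7s}$ of them. None of them is
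safe, by Lemma~\ref{lem:safe} and the monotonicity of $\chi$.

Let $X\times Y$ be one of them, with fixed set $I$. Since it is not safe, every
placement encoded in it leaves some row touched by $I$ unplaced. There are at
most $6s$ touched rows. Split $X\times Y$ according to the values $(x_e,y_e)$
at the sides $e$ that form the left ends of these rows. This gives at most
$m^{12s}$ rectangles. Within one of them, all encoded placements have the same
flow through these sides, so they leave the same nonempty set of touched rows
unplaced. Each of these rectangles is therefore labelled.

We obtain at most $m^{19s}=L$ disjoint labelled rectangles. Their intersections
with $(A\setminus A_0)\times(B\setminus B_0)$ form the required partition.
\end{proof}

\subsection{Safe rectangles are hard}

\begin{proof}[Proof of Lemma~\ref{lem:safe}]
Let $\pi^*$ be a placement that witnesses safety. Let $\pi_0$ be its
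restriction to the pigeons whose row, or whose hole, is touched by $I$. Let $H$
be the set of holes that are neither touched by $I$ nor used by $\pi_0$. Each
touched line excludes at most one hole, so $h=|H|\ge k-9s$. We use the measure
$W$ defined by $\pi_0$ and $H$.

Every placement $\pi=\pi(\sigma,U)$ has the same flow as $\pi^*$ along each
touched line. For rows, this holds because $\pi_0$ already places them. A
touched column is either used by $\pi_0$, or is empty in both $\pi^*$ and
$\pi$. Hence $z_e(\pi)=g(x_e,y_e)$ for all $e\in I$.

Let $p$ and $p'$ be the densities, relative to the uniform measure, of the
coordinates outside $I$ of a uniform element of $X$ and of $Y$. The fixed
values on $I$ occur with probability $(m|\Gamma_1|)^{-|I|}$ under $\Pr_\pi$.
Therefore
\[\Pr\nolimits_\pi[X\times Y]=\eta\cdot\E\nolimits_\pi[p(x)p'(y)],
\qquad\text{where }
\eta=\mu(X)\mu(Y)\bigl(m/|\Gamma_1|\bigr)^{|I|}\ge m^{-7s}.\]

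Group the terms of~\eqref{eq:fourier} by their support, and write
$\E_\pi[p(x)p'(y)]=\sum_SF_S(\pi)$, where $S$ ranges over the sets disjoint
from $I$. We have $F_\emptyset=1$. The marginal of $p$ on $S$ has mean $1$ and
is at most $K^{|S|}$. So Parseval gives
$\sum_{\supp\xi=S}|\widehat p(\xi)|^2\le K^{|S|}$, and the same holds for $p'$.
By Cauchy--Schwarz,
\[|F_S(\pi)|\le(K\rho)^{|S|}.\]

For fixed $\sigma$, the value $F_S(\pi(\sigma,U))$ depends on at most $3|S|$
holes, by~\eqref{eq:local}. Since $\ell^3K\rho\le\ell^{-2}$,
Lemma~\ref{lem:beta} gives
\[W(X\times Y)\ge\eta\beta_h\Bigl(1-\sum_{S\ne\emptyset}(\ell^3K\rho)^{|S|}\Bigr)
\ge\eta\beta_h\bigl(2-(1+\ell^{-2})^\ell\bigr)\ge\frac{\eta\beta_h}2.\]
Also $1/\beta_h=\Delta\binom{\Delta+h}{h}\le(k+1)2^{k+1}\le4^k$. Dividing by
the bound of Lemma~\ref{lem:small}, and using $k\ge500s$, we get
\[\chi(X\times Y)\ge\frac{m^{-7s}}{2\cdot4^k}\cdot\frac{m^{(k-9s)/15}}{2^k}
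\ge16^{-k}m^{25s}.\]
For large $k$ we have $16^k\le m^s$, so the right-hand side exceeds $2L$.
\end{proof}

\subsection{A two-sided partition}

We start with the density-restoring partition of G\"o\"os, Pitassi and
Watson~\cite{GPW20}, together with a weighted count of its parts.

\begin{claim}\label{clm:restore}
Let $X$ be a nonempty set whose elements agree on $I$. Then $X$ has a partition
into sets $X_1,X_2,\dots$ such that each $X_j$ is $(I\cup J_j)$-dense for some
$J_j$ disjoint from $I$, and
\[\sum_j(K/m)^{|J_j|}\le\ell^2.\]
\end{claim}
\begin{proof}
Let $Z_j=X\setminus(X_1\cup\dots\cup X_{j-1})$. While $Z_j$ is nonempty, choose
an inclusion-maximal set $J_j$, disjoint from $I$, for which some $\alpha$ has
$\Pr_{x\in Z_j}[x_{J_j}=\alpha]\ge(K/m)^{|J_j|}$. The empty set has this
property, so $J_j$ exists. Let $X_j=\{x\in Z_j:x_{J_j}=\alpha\}$. By
maximality, $X_j$ is $(I\cup J_j)$-dense. Finally,
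\[\sum_j(K/m)^{|J_j|}\le\sum_j\frac{|X_j|}{|Z_j|}\le\sum_{i=1}^{|X|}\frac1i
\le1+\ell\ln m\le\ell^2.\qedhere\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:partition}]
We may assume that $A\times B$ is nonempty. Fix one partition as in
Claim~\ref{clm:restore} for every pair $(X,I)$. Starting from $X=A$, $Y=B$ and
$I=\emptyset$, repeat the following round, branching over all nonempty choices.
\begin{enumerate}
\item Replace $X$ by one of its parts, with newly fixed set $J$. Restrict $Y$
to one value of $y_J$. Add $J$ to $I$.
\item Replace $Y$ by one of its parts, with newly fixed set $J'$. Restrict $X$
to one value of $x_{J'}$. Add $J'$ to $I$. If $J'=\emptyset$, stop.
\end{enumerate}
The final rectangles partition $A\times B$. Each is $I$-dense for its final set
$I$, because the last step leaves $X$ unchanged. Each is reached in at most
$|I|+1$ rounds.

\emph{Histories.} Alice's \emph{history} records, for each round, the part that
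she took in step 1, the set $J'$ and the value $x_{J'}$. It determines the
current $X$ and $I$. It does not record any of Bob's symbols, and this is why
the errors will be whole rows. Define the weight of her history as the product,
over its rounds, of
\[\frac1{\ell^2}\Bigl(\frac Km\Bigr)^{|J|}\cdot
  \frac13\Bigl(\frac1{\ell m}\Bigr)^{|J'|}.\]
Given the earlier rounds, the first factor sums to at most $1$ over the parts,
by Claim~\ref{clm:restore}. The second sums to at most $(1+1/\ell)^\ell/3\le1$
over the pairs $(J',x_{J'})$. A history is complete exactly when it reaches a
round with $J'=\emptyset$, so no complete history extends another. Hence the
weights of Alice's complete histories sum to at most $1$.

Bob's history records, for each round, the set $J$, the value $y_J$ and the
part that he took in step 2. Its weight is defined by the same formula with $J$
and $J'$ exchanged. The weights of his complete histories also sum to at
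most $1$.

\emph{Errors.} Let $A_0$ be the union of the sets $X$ given by those complete
histories of Alice whose weight $w$ satisfies $\mu(X)<\ell^{-s}w$. Define $B_0$
in the same way. Both sets have measure at most $\ell^{-s}$.

Keep the final rectangles $X\times Y$ that meet
$(A\setminus A_0)\times(B\setminus B_0)$. Consider one of them, and let
$w_A,w_B$ be the weights of its two histories. A round contributes to $w_Aw_B$
the factor
\[\frac1{9\ell^4}\Bigl(\frac K{\ell m^2}\Bigr)^{|J|+|J'|}
\ge\ell^{-5}\Bigl(\frac{\ell^6}{m^2}\Bigr)^{|J|+|J'|}.\]
There are at most $|I|+1$ rounds, and both $X$ and $Y$ are fixed on $I$. Thus
\[m^{-2|I|}\ge\mu(X)\mu(Y)\ge\ell^{-2s}w_Aw_B\ge\ell^{|I|-2s-5}\,m^{-2|I|}.\]
Comparing the two ends gives $|I|\le2s+5\le3s$. The same chain then gives
$\mu(X)\mu(Y)\ge\ell^{-3s}m^{-6s}\ge m^{-7s}$.
\end{proof}

\subsection{Wrapping up}

\begin{lemma}\label{lem:final}
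Every $(k,q)$-distinguisher has at least $\ell^s/2$ gates.
\end{lemma}
\begin{proof}
Suppose that some distinguisher has fewer gates. We process its gates in
topological order and maintain a rectangle $R$, initially
$\Sigma^\ell\times\Sigma^\ell$, such that $\chi(R_v\cap R)\le L$ for every
processed gate $v$. This holds for variables and constants. For the next gate
$v$, inequality~\eqref{eq:subadd} gives $\chi(R_v\cap R)\le2L$. Apply
Lemma~\ref{lem:compress} to $R_v\cap R$, and delete the resulting rows and
columns from $R$. This establishes the bound for $v$ and preserves it for the
earlier gates.

At the end, the output gate gives $\chi(R)\le L$. Both factors of $R$ still have
measure at least $1/2$. Since $K\ge2$, the rectangle $R$ is $\emptyset$-dense,
and it is safe because there is nothing to check. This contradicts
Lemma~\ref{lem:safe}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:circuits}]
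The upper bound was given in Section~\ref{sec:upper}. For the parameters of
this section, $k^2m^8=O(k^{962})$. By (a), a monotone circuit for $\PM_{T_n}$
yields a $(k,q)$-distinguisher with $k=\Omega(n^{1/962})$. By
Lemma~\ref{lem:final}, its size is $2^{\Omega(k\log k)}$, which exceeds
$2^{n^{1/1000}}$ for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bipartite}, item 2]
Take two of the bipartite graphs from (b), each with at most $N/2$ vertices.
The first has the constant $q$ of Section~\ref{sec:formulas} and
$k=\Omega(\sqrt N)$. The second has the parameters of this section and
$k=N^{\Omega(1)}$. Form their disjoint union, add isolated white vertices to
reach $N$ vertices, and let $t$ be the number of black vertices. Setting all
edges of one graph to $1$ leaves a distinguisher for the other. The two lower
bounds follow.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:minors}]
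If $\mathcal C$ has bounded treewidth, Lemma~\ref{lem:separator} gives monotone
circuits of logarithmic depth, and hence of polynomial size. Otherwise
$\mathcal C$ contains every planar graph, since excluding a planar minor bounds
the treewidth~\cite{RS86}. Theorem~\ref{thm:circuits} then applies.
\end{proof}

\end{document}
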